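\documentclass[11pt, reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[letterpaper, margin=1.25in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Spectral rigidity of the hemisphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The round hemisphere has explicit Dirichlet and Neumann eigenvalues, and all of its billiard trajectories are closed. We ask whether any other compact connected Riemannian manifold with boundary has the same eigenvalues. We prove that, in dimensions two through six, the hemisphere is determined by its Dirichlet spectrum alone, and also by its Neumann spectrum alone, with no assumption on the curvature, the topology, or the shape of the boundary. Two results valid in every dimension supply the control at the boundary that the heat invariants lack. The first is a sharp lower bound for the boundary volume of a periodic billiard, in which equality forces the boundary to be totally geodesic. The second states that, if the spectrum is asymptotic to that of the hemisphere, then the third normal derivative of the metric also vanishes on the boundary.
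\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,g)$ denotes a compact connected $C^\infty$ Riemannian manifold of dimension $n\geq2$ whose boundary $N$ is not empty. Fix either the Dirichlet or the Neumann condition, and let $\Delta$ be the nonnegative Laplacian with that condition. Its eigenvalues, listed with multiplicity, are written $\lambda_1\leq\lambda_2\leq\cdots$. By Weyl's law they determine $n$. Kac's question \cite{Kac}, in its Riemannian form, asks whether they determine $(M,g)$. See \cite{ZelditchSurvey} for a survey of positive results.

The classical answers for manifolds with boundary prescribe the metric in advance. Among Euclidean domains, balls are determined by their spectrum through the isoperimetric inequality, and ellipses of small eccentricity are determined among smooth planar domains \cite{HZ}. For closed manifolds one can do without such a restriction: the round sphere $\Sph^n$ is determined among all closed Riemannian manifolds when $n\leq6$ \cite{BGM,Tanno}. To our knowledge, no manifold with nonempty boundary, even a surface, was known to be determined in this unrestricted sense by its Dirichlet spectrum or by its Neumann spectrum.

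The natural candidate is the closed unit hemisphere $\Sph^n_+$. Its Dirichlet and Neumann eigenfunctions are the spherical harmonics that are, respectively, odd and even across the equator. Write $\mu_1\leq\mu_2\leq\cdots$ for its eigenvalues under the boundary condition fixed above. Each has the form
\begin{equation}\label{eq:model}
  \ell(\ell+n-1)=(\ell+\rho)^2-\rho^2,\qquad \ell\in\Z_{\geq0},\quad \rho=\frac{n-1}{2}.
\end{equation}
Thus the frequencies $\sqrt{\mu_k}$ approach an arithmetic progression. Correspondingly, each billiard trajectory closes after time $2\pi$ and two reflections. We study how much of the geometry these properties force.

\subsection{Spectral rigidity of the hemisphere}

Our main result answers Kac's question for the hemisphere in all the dimensions covered by Tanno's theorem for the sphere.

\begin{maintheorem}\label{thm:A}
Suppose either that $\lambda_k=\mu_k$ for every $k$, or that $n\geq3$ and
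\[
  \lambda_k-\mu_k=o(k^{-2/n})\quad\text{as}\quad k\to\infty.
\]
If $n\leq6$, then $(M,g)$ is isometric to $\Sph^n_+$. The same holds for $n\geq7$ if $g$ is Einstein or locally conformally flat.
\end{maintheorem}

\noindent We do not settle the case of general metrics in dimensions $n\geq7$. The obstacle is the same interior curvature term as in the problem for the closed sphere, which is recorded as open in \cite{ZelditchSurvey}.

The strategy is taken from Speciel's proof that Euclidean balls are determined by their Steklov spectrum \cite{Speciel}, which builds on \cite{PS}. There, the spectrum makes the wave group at one time a compact perturbation of a scalar, Egorov's theorem turns this into periodicity of the geodesic flow, and periodicity controls a term of a heat invariant that has no sign. Earlier links between clustered spectra and closed geodesics appear in \cite{DG,Zelditch96}. Liu and Xu \cite{LX} have recently used the same compactness argument for $\mathbb{CP}^n$ among K\"ahler manifolds.

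In our problem the terms without a sign lie on the boundary. They involve the second fundamental form of $N$ and the normal derivative of the scalar curvature. For Einstein manifolds, Park \cite{Park} recovers information on the second fundamental form by comparing the heat invariants of several spectra. With one spectrum and an arbitrary metric, we remove these terms by the two theorems below. Theorem~\ref{thm:A} is deduced from them in Section~\ref{sec:heat}.

\subsection{Periodic billiards and the geometry of the boundary}

A \emph{billiard trajectory} is a unit-speed broken geodesic in $M$ that meets $N$ only transversally, at a discrete set of times, and obeys the law of reflection there. A unit vector, and the trajectory it starts, are \emph{regular} if this trajectory exists on $[0,2\pi]$. Regular vectors form an open set, and almost every trajectory exists for all time \cite[Section~1.3]{SV}. We call the billiard flow \emph{$2\pi$-periodic} if every regular trajectory closes up at time $2\pi$. This imposes no condition on rays tangent to $N$.

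\begin{maintheorem}\label{thm:B}
If the billiard flow of $(M,g)$ is $2\pi$-periodic, then
\[
  \frac{\vol(N)}{\vol(M)}\geq\frac{\vol(\Sph^{n-1})}{\vol(\Sph^n_+)}.
\]
If equality holds, then every regular trajectory reflects exactly twice per period and $N$ is totally geodesic.
\end{maintheorem}

\noindent Theorem~\ref{thm:B} is proved in Section~\ref{sec:billiards}. No convexity is assumed, and geodesics may touch $N$ to infinite order. The main point is to find tangent rays near which all small reflections displace a trajectory in the same direction, so that they cannot cancel.

Near $N$, write $g=\dd y^2+g_y$, where $y$ is the distance to $N$ and $g_y$ is a family of metrics on $N$. The \emph{double} $\widehat M$ consists of two copies of $M$ glued along $N$, with metric $\dd y^2+g_{|y|}$ near $N$.

\begin{maintheorem}\label{thm:C}
Let $n\geq2$ and suppose $\lambda_k-\mu_k\to0$. Then
\[
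  \partial_yg_y=\partial_y^3g_y=0\quad\text{at }y=0.
\]
The double $\widehat M$ is simply connected, its metric is $C^4$, and all of its geodesics are $2\pi$-periodic.
\end{maintheorem}

\noindent We prove Theorem~\ref{thm:C} in Section~\ref{sec:beams}. The first derivative vanishes by Theorem~\ref{thm:B}. For the third, we test $\Delta$ on Gaussian beams along closed geodesics of $N$, using expansions of the kind developed in \cite{Ralston,Zelditch97}. The normal variable ranges over a half-line, and this produces a second-order term of one sign that is absent on the whole line.

\section{Spectral rigidity of the hemisphere}\label{sec:heat}

This section derives Theorem~\ref{thm:A} from Theorem~\ref{thm:C}. Write $S$ for the scalar curvature, $E$ for the trace-free Ricci tensor, $W$ for the Weyl tensor, and $\nu$ for the inward unit normal.

\subsection{Heat invariants}

As $t\to0$, we have \cite{BG}
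\[
  \Tr(e^{-t\Delta})=(4\pi t)^{-n/2}\bigl(A_0+A_1t^{1/2}+A_2t+A_3t^{3/2}+A_4t^2+o(t^2)\bigr).
\]
Here $A_0=\vol(M)$ and $A_1=\mp\frac{\sqrt\pi}{2}\vol(N)$, with the upper sign for the Dirichlet condition. When $N$ is totally geodesic,
\begin{equation}\label{eq:heat}
  A_2=\frac16\int_MS,\qquad
  A_4=\frac1{360}\int_M\bigl(5S^2-2|\mathrm{Ric}|^2+2|\mathrm{Rm}|^2\bigr)+c\int_N\partial_\nu S,
\end{equation}
where $c$ depends only on the boundary condition.

\begin{lemma}[cf.\ Lemma 2.1 in \cite{Speciel}]\label{lem:heat}
If $\lambda_k-\mu_k\to0$, then $A_0,A_1,A_2$ agree with the coefficients of $\Sph^n_+$. Under the assumptions of Theorem~\ref{thm:A}, so do $A_3$ and $A_4$.
\end{lemma}

\begin{proof}
For equal spectra there is nothing to prove. Otherwise $\lambda_k-\mu_k=o(k^{-2a/n})$, with $a=0$ in the first case and $a=1$ in the second. In both, $a<n/2$. Fix $\varepsilon>0$. By Weyl's law and the mean value theorem, the two heat traces differ by at most
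\[
  C_\varepsilon t+\varepsilon t\sum_{k\geq1}k^{-2a/n}e^{-c_0tk^{2/n}}
  \leq C_\varepsilon t+C\varepsilon\, t^{1+a-n/2},
\]
with $c_0,C>0$ independent of $\varepsilon$. The difference is therefore $o(t^{1+a-n/2})$.
\end{proof}

\subsection{Constant curvature}

Once the boundary terms are gone, the curvature decomposition used in \cite{BGM,Tanno} applies.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Theorem~\ref{thm:C}, $N$ is totally geodesic, and $S$ extends to a $C^2$ function on $\widehat M$ that is even in $y$. Hence $\partial_\nu S=0$. Lemma~\ref{lem:heat} gives
\begin{equation}\label{eq:vol}
  \vol(\widehat M)=\vol(\Sph^n),\qquad \int_{\widehat M}S=n(n-1)\vol(\Sph^n).
\end{equation}
Insert $|\mathrm{Ric}|^2=|E|^2+\frac1nS^2$ and $|\mathrm{Rm}|^2=|W|^2+\frac4{n-2}|E|^2+\frac2{n(n-1)}S^2$ into \eqref{eq:heat}. By \eqref{eq:vol}, equality of $A_4$ becomes
\[
  \int_M\Bigl(2|W|^2+\frac{2(6-n)}{n-2}|E|^2+\Bigl(5-\frac2n+\frac4{n(n-1)}\Bigr)\bigl(S-n(n-1)\bigr)^2\Bigr)=0.
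\]
The term in $W$ is absent for $n\leq3$, and the term in $E$ is absent for $n=2$. If $n\leq5$ or $g$ is Einstein, it follows that $g$ has constant curvature one.

In the remaining cases $n\geq6$ and $W=0$, either by this identity or by assumption. The Weyl--Schouten theorem, whose classical proof applies to $C^4$ metrics, shows that $\widehat M$ is locally conformally flat. As $\widehat M$ is compact and simply connected, its developing map is a conformal diffeomorphism onto $\Sph^n$ \cite{Kuiper}. By \eqref{eq:vol}, its metric attains the minimum of the Yamabe functional in the round conformal class. The minimizers have constant curvature \cite[Section~3]{LP}, and \eqref{eq:vol} makes this constant one.

In every case $\widehat M$ has curvature one and the volume of $\Sph^n$, so it is $\Sph^n$. The closed totally geodesic hypersurface $N$ is then an equator, and $M$ is a hemisphere.
\end{proof}

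\section{Periodic billiards}\label{sec:billiards}

We turn to Theorem~\ref{thm:B}. Embed $M$ isometrically in a closed connected smooth Riemannian $n$-manifold $\widetilde M$. Write $M=\{b\geq0\}$ and $N=\{b=0\}$, where $b$ is smooth and equals the signed distance near $N$. Let $G_t$ be the geodesic flow on the unit tangent bundle $S\widetilde M$, let $\gamma_q$ be the geodesic of $\widetilde M$ with initial vector $q$, and put $b_t(q)=b(\gamma_q(t))$. For $q$ based on $N$, denote its mirror image by $\bar q$. Let $\partial_+$ be the set of unit vectors on $N$ pointing strictly inward. Since the flow is transversal to $\partial_+$, regular vectors are dense in $\partial_+$. Sums and differences of nearby points are taken in a chart.

\subsection{Tangent geodesics}

Identify $T_pS\widetilde M$ with a space of Jacobi fields along $\gamma_p$. Suppose $\gamma_p$ is tangent to $N$ at time $c$. Let $X_c$ be the normal Jacobi field with $X_c(c)=0$ and $X_c'(c)=\nu$, and let $\ell_c=\mathrm d_pb_c$. Then
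\[
  \ell_c(J)=\ip{J(c)}{\nu}=\ip{X_c'}{J}-\ip{X_c}{J'}.
\]
The Wronskian on the right is constant in time and nondegenerate on normal Jacobi fields. Hence $\ell_c\neq0$, and for two tangency times $c,c'$,
\begin{equation}\label{eq:dual}
  \ell_c=\alpha\ell_{c'}\quad\Longrightarrow\quad X_c=\alpha X_{c'}.
\end{equation}
In particular, if all the $\ell_c$ are proportional, then the tangency times are zeros of one nontrivial Jacobi field and so are isolated.

For a billiard trajectory $x$, the vector $q(t)=G_{-t}x'(t)$ is constant between reflections. At a reflection, $x'$ jumps by $2\theta\nu$ for some $\theta>0$, which we call the \emph{size} of the reflection. Differentiating the flow gives
\begin{equation}\label{eq:jump}
  q(t+)-q(t-)=2\theta\,(X_c+o(1))\qquad\text{as }(t,q(t-))\to(c,p).
\end{equation}
There may be many reflections near a degenerate tangency. The next lemma bounds their total size.

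\begin{lemma}\label{lem:stable}
Let $\gamma$ be a unit-speed geodesic segment in $M$, defined near $t=0$, that meets $N$ only at $t=0$. For small fixed $\delta>0$, consider billiard trajectories $x$ on $[-\delta,\delta]$. As $x'(-\delta)\to\gamma'(-\delta)$, the reflection times of $x$ tend to $0$, and so does the sum of the sizes.
\end{lemma}

\begin{proof}
Work in a chart at $\gamma(0)$. Let $\varepsilon\leq\delta$ be the distance between the initial vectors, let $t_k,\theta_k$ be the reflection times and sizes, and set
\[
  w=x-\gamma,\qquad P(t)=\sum_{t_k\leq t}2\theta_k,\qquad m(t)=\int_{-\delta}^tP.
\]
Between reflections, $|w''|\leq C(|w|+|w'|)$. As $P$ is nondecreasing, Gronwall's inequality gives $|w|+|w'|\leq C(\varepsilon+P)$. With $\nu_0$ the normal at $\gamma(0)$, it follows that
\[
  w'=P\nu_0+O(\delta P+\varepsilon),\qquad w=m\nu_0+O(\delta m+\varepsilon).
\]
For small $\delta$ we obtain $b(x(t))\geq b(\gamma(t))+\frac12m(t)-C\varepsilon$. Thus $b(\gamma(t_k))\leq C\varepsilon$, and all $t_k$ lie in an interval $(-\eta,\eta)$ with $\eta\to0$ as $\varepsilon\to0$.

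The function $f=b\circ x$ has bounded second derivative between reflections, and $|f'|$ is unchanged by each reflection. Since $f'(-\eta)=O(\eta+\varepsilon)$, also $f'(\eta)=O(\eta+\varepsilon)$. Finally, $P(\delta)=f'(\eta)-f'(-\eta)+O(\eta)\to0$.
\end{proof}

\subsection{Counting reflections}

\begin{proposition}\label{prop:two}
If the billiard flow is $2\pi$-periodic, then every regular trajectory reflects at least twice per period.
\end{proposition}

\begin{proof}
Suppose not. We first construct a vector $p$ over the interior of $M$, an open set $U\subset S\widetilde M$ whose boundary contains $p$ and is smooth there, a time $T\leq2\pi$, and a smooth map $F$ defined near $p$, such that:
\begin{enumerate}
\item $\gamma_q([0,T])\subset M$ for $q\in U$, and $\gamma_p$ meets $N$ at some time in $(0,T)$ but not at time $T$;
\item $F=\Id$ on $U$;
\item a billiard trajectory $x$ with $q(T)$ close to $p$ satisfies $x'(2\pi)=F(q(T))$.
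\end{enumerate}

Assume that some regular trajectory has no reflection. The set of $q$ with $\gamma_q([0,2\pi])\subset M\setminus N$ is then a nonempty proper open subset of $S\widetilde M$, on which $G_{2\pi}=\Id$. It contains a coordinate ball $U$ with a boundary point $p$ outside the set. The geodesic $\gamma_p$ is closed, lies in $M$, and touches $N$. At each tangency time $c$, the function $b_c$ is nonnegative on $U$ and vanishes at $p$. The $\ell_c$ are therefore proportional, and the tangency times are isolated. After moving $p$ and $U$ by the flow, $p$ lies over the interior. Take $T=2\pi$ and $F=G_{2\pi}$.

Assume instead that some regular trajectory has exactly one reflection per period. Let $V\subset\partial_+$ be the nonempty open set of initial vectors of such trajectories, so that $G_{2\pi}q=\bar q$ on $V$. No normal vector $\nu$ belongs to $V$, because $G_{2\pi}\nu=-\nu$ would give $\gamma_\nu(t)=\gamma_\nu(2\pi-t)$ and hence $\gamma_\nu'(\pi)=0$. Every component of $\partial_+$ contains normal vectors. So $V$ contains a coordinate ball $V_0$ with a boundary point $p_0\in\partial_+\setminus V$. By continuity, $\gamma_{p_0}([0,2\pi])\subset M$ and $G_{2\pi}p_0=\bar p_0$. Since $p_0\notin V$, this geodesic touches $N$ at some time in $(0,2\pi)$. For small $\tau>0$, take
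\[
  p=G_\tau p_0,\qquad U=\{G_tq:q\in V_0,\ 0<t<2\tau\},\qquad T=2\pi-2\tau.
\]
Let $F$ follow the geodesic flow for time $2\pi$, reflecting only at the transversal crossing near time $2\pi-\tau$. This gives (1)--(3) in both cases.

We now derive a contradiction. By (1), for each tangency time $c\in(0,T)$ the covector $\ell_c$ is a positive multiple of the inner conormal of $U$ at $p$. So there are finitely many such times, and by \eqref{eq:dual} the $X_c$ are positive multiples of one vector. Let $Y$ point strictly into $U$ at $p$, and choose regular vectors
\[
  p_i=p-\varepsilon_iY+o(\varepsilon_i),\qquad\varepsilon_i\downarrow0.
\]
Let $q_i(t)$ be associated with the trajectory of $p_i$, and let $\Theta_i$ be the total size of its reflections in $[0,T]$. Apply Lemma~\ref{lem:stable} at each tangency in turn. It shows that $\Theta_i\to0$ and that these reflections accumulate only at tangency times. Summing \eqref{eq:jump}, we find a constant $c_0>0$ with
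\[
  q_i(t)=p_i+O(\Theta_i)\quad(0\leq t\leq T),\qquad |q_i(T)-p_i|\geq c_0\Theta_i.
\]
By (2), $F(q)=q+O(|q-p|^2)$. By (3) and periodicity, $F(q_i(T))=p_i$. Hence $\Theta_i=O((\varepsilon_i+\Theta_i)^2)$, and so $\Theta_i=O(\varepsilon_i^2)$. At a tangency time $c$ we then have
\[
  b_c(q_i(c))=-\varepsilon_i\ell_c(Y)+o(\varepsilon_i)<0.
\]
This places the trajectory outside $M$ at time $c$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Santal\'o's formula for the flux through $\partial_+$, the Liouville average of the number of reflections in time $2\pi$ is a dimensional constant times $\vol(N)/\vol(M)$. On the hemisphere this average is two, so Proposition~\ref{prop:two} gives the inequality. Assume equality. The number of reflections per period is locally constant on the regular set, so it is always two.

For a unit vector $v$ tangent to $N$, put $k(v)=(b\circ\gamma_v)''(0)$. We must show that $k=0$. If $k(v)<0$, a trajectory leaving $N$ close to $v$ with size $\theta$ returns after time $O(\theta)$ with size $O(\theta)$. Repeating this gives regular trajectories with three reflections in a short time. Thus $k\geq0$.

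Suppose the open set $\mathcal C=\{k>0\}$ is not empty. Call $\tau\in(0,2\pi)$ a \emph{closing time} of $v\in\mathcal C$ if
\[
  \gamma_v([\tau-2\pi,\tau])\subset M,\qquad \gamma_v(\tau)\in N,\qquad \overline{G_\tau v}=G_{\tau-2\pi}v.
\]
If regular vectors $p_i\in\partial_+$ tend to $v$, each has exactly one reflection time $\tau_i\in(0,2\pi)$. As $k(v)>0$, the $\tau_i$ stay away from $0$ and $2\pi$, and every limit point is a closing time of $v$. Likewise, if $v_i\to v$ in $\mathcal C$, then every limit point of closing times of the $v_i$ is a closing time of $v$.

Let $\vartheta(v)\geq0$ be the normal component of $G_{\tau-2\pi}v$. If it is zero, $\gamma_v$ is $2\pi$-periodic and lies in $M$. If it is positive, $\tau$ is the first time at which $\gamma_v$ leaves $M$. Consequently $\vartheta$ does not depend on the choice of closing time and is continuous on $\mathcal C$. Where $\vartheta>0$, the closing time is unique and continuous.

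Fix $v\in\mathcal C$, with $\vartheta(v)>0$ if this is possible. Near $v$, the function $\beta(q)=\min_{|t|\leq\delta}b_t(q)$ is smooth for small $\delta$, and $\mathrm d_v\beta=\ell_0$. The hypersurface $Z=\{\beta=0\}$ is swept out by flowing nearby vectors of $\mathcal C$ for a short time. It is tangent to $X_0$, since $\ell_0(X_0)=0$. Choose regular $p_i\in\partial_+$ with
\begin{equation}\label{eq:pencil}
  p_i=v+\varepsilon_iX_0+o(\varepsilon_i),\qquad \bar p_i=v-\varepsilon_iX_0+o(\varepsilon_i),\qquad\varepsilon_i\downarrow0.
\end{equation}
After passing to a subsequence, their reflection times $\tau_i$ tend to a closing time $\tau$ of $v$.

Suppose $\vartheta(v)>0$. Let $F$ follow the geodesic flow for time $2\pi$, reflecting only at the transversal crossing near time $\tau$. This map is smooth near $v$, fixes nearby vectors of $\mathcal C$, and commutes with the flow. So $F=\Id$ on $Z$, and $\mathrm d_vF(X_0)=X_0$. But $F(p_i)=\bar p_i$, and \eqref{eq:pencil} gives $\mathrm d_vF(X_0)=-X_0$, a contradiction.

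Otherwise $\vartheta=0$ on $\mathcal C$. Then $G_{2\pi}=\Id$ on $Z$, and $b_t\geq0$ on $Z$ for every $t$. Since $b_\tau(v)=0$, we have $\ell_\tau=\alpha\ell_0$ with $\alpha\neq0$. We claim that $\alpha>0$. Indeed, $\beta(p_i)<0$ because $\gamma_{p_i}$ crosses $N$ at time zero. Move from $p_i$ to $Z$ in a fixed direction on which $\ell_0$ is positive. If $\alpha<0$, then $b_{\tau_i}$ strictly decreases along this short segment, starting from $b_{\tau_i}(p_i)=0$. It would be negative on $Z$, which proves the claim.

Let $\theta_i$ be the size of the reflection at $\tau_i$. By \eqref{eq:dual} and \eqref{eq:jump},
\[
  G_{-2\pi}\bar p_i=p_i+2\theta_i(\alpha X_0+o(1)).
\]
Since $\mathrm d_vG_{-2\pi}(X_0)=X_0$, equation \eqref{eq:pencil} gives $(\varepsilon_i+\alpha\theta_i)X_0=o(\varepsilon_i+\theta_i)$. This is impossible for $\alpha>0$. Hence $\mathcal C$ is empty.
\end{proof}

\section{The metric at the boundary}\label{sec:beams}

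It remains to establish Theorem~\ref{thm:C}. We assume throughout this section that $\lambda_k-\mu_k\to0$.

\subsection{Periodicity from the spectrum}

Write $\Phi$ for the time-$2\pi$ billiard map and $\mathcal U=e^{-2\pi i\sqrt\Delta}$, and identify vectors with covectors. We use Egorov's theorem for transversally reflected rays in the following form. Let $p$ be regular, with $p$ and $\Phi(p)$ over the interior. Let $A$ be a classical pseudodifferential operator of order zero, compactly supported in the interior and microsupported in a small enough conic neighborhood of $p$. Then $\mathcal UA\mathcal U^*$ is, modulo a compact operator, a pseudodifferential operator with principal symbol $\sigma_A\circ\Phi^{-1}$. See \cite{ZZ}, and \cite[Chapter~3]{SV} for the underlying parametrix under either boundary condition.

\begin{proposition}[cf.\ Proposition 2.5 in \cite{Speciel}]\label{prop:egorov}
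The billiard flow is $2\pi$-periodic, every regular trajectory reflects twice per period, and $N$ is totally geodesic.
\end{proposition}

\begin{proof}
By \eqref{eq:model}, the eigenvalues of $\mathcal U$ tend to $(-1)^{n-1}$, so $\mathcal U-(-1)^{n-1}\Id$ is compact. For $p$ and $A$ as above, $\mathcal UA\mathcal U^*-A$ is then compact, and its principal symbol must vanish. If $\Phi(p)\neq p$, this fails for a symbol equal to $1$ at $p$ and $0$ at $\Phi(p)$. So $\Phi(p)=p$. Regular trajectories that start or end on $N$ are handled by a small shift of time. Finally, Lemma~\ref{lem:heat} shows that $M$ and $N$ have the same volumes as $\Sph^n_+$ and $\Sph^{n-1}$, so equality holds in Theorem~\ref{thm:B}.
\end{proof}

In particular $\partial_yg_y=0$ at $y=0$. The metric of $\widehat M$ is therefore $C^{2,1}$, and its geodesic flow is $C^1$. Along a unit-speed geodesic $\gamma$ of $N$, the Jacobi equation splits into the Jacobi equation of $N$ and the scalar equation
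\begin{equation}\label{eq:hill}
  Y''+KY=0,
\end{equation}
where $K(s)$ is the sectional curvature of the plane spanned by $\gamma'(s)$ and $\nu$.

\begin{lemma}\label{lem:double}
All geodesics and all normal Jacobi fields of $\widehat M$ are $2\pi$-periodic. Each nontrivial real solution of \eqref{eq:hill} has exactly two zeros per period. Moreover, $\widehat M$ is simply connected.
\end{lemma}

\begin{proof}
A geodesic of $\widehat M$ not contained in $N$ is nowhere tangent to $N$, so it projects to a regular trajectory. It therefore crosses $N$ exactly twice in time $2\pi$, in opposite directions, and has least period $2\pi$. By continuity the time-$2\pi$ flow is the identity, and so is its derivative. A nontrivial real solution of \eqref{eq:hill} has simple zeros and is a $C^1$ limit of rescaled $y$-coordinates of such geodesics. It thus has two zeros per period.

On every geodesic of length $2\pi$, the index form with fixed endpoints has nullity $n-1$. Its index is therefore the same for all of them, and it is positive by the statement just proved about \eqref{eq:hill}. Suppose a closed geodesic minimizes length in a nontrivial free homotopy class. Its length $\ell$ must be less than $2\pi$, so it lies in $N$. By minimality, $-\partial_s^2-K$ is nonnegative on $\R/\ell\Z$. Sturm comparison with its positive ground state shows that a nontrivial solution of \eqref{eq:hill} has at most one zero on $\R$, a contradiction.
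\end{proof}

\subsection{Gaussian beams along the boundary}

Fix a unit-speed geodesic $\gamma$ of $N$. Take Fermi coordinates $(s,z)$ along $\gamma$ in $N$, with $z\in\R^{n-2}$ referred to a parallel frame, and put $x=(z,y)$. When $n=2$ the variable $z$ is absent. The Taylor expansion of the metric has no terms of degree one in $y$, so
\begin{align*}
  g^{ss}&=1+\ip{R(s)z}{z}+K(s)y^2+a(s)y^3+p_3(s,z)+y^2p_1(s,z)+O(|x|^4),\\
  g^{sz}&=p_2(s,z)+y^2p_0(s)+O(|x|^3),\qquad g^{zz}=\Id+O(|x|^2),
\end{align*}
and $\sqrt{\det g}=1+O(|x|^2)$. Here $R$ is the Jacobi operator of $N$, each $p_i$ is a homogeneous polynomial of degree $i$ in $z$, and
\begin{equation}\label{eq:a}
  a(s)=-\tfrac16\,\partial_y^3g_y(\gamma'(s),\gamma'(s))\big|_{y=0}.
\end{equation}
Our aim is to prove that $a=0$.

Conjugate $\Delta$ by $e^{i\kappa s}$ and replace $x$ by $\kappa^{-1/2}x$. The result has the expansion
\begin{equation}\label{eq:expansion}
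  \kappa^2+\kappa L_0+\kappa^{1/2}L_1+L_2+O(\kappa^{-1/2})
\end{equation}
on functions that are Schwartz in $x$, where
\[
  L_0=-2i\partial_s-\partial_z^2-\partial_y^2+\ip{Rz}{z}+Ky^2,\qquad
  L_1=ay^3+P_1+y^2P_2.
\]
The operators $P_1=p_3-i(p_2\cdot\partial_z+\partial_z\cdot p_2)$ and $P_2=p_1-2ip_0\cdot\partial_z$ are symmetric and odd under $z\mapsto-z$. All we need about $L_2$ is that it is a differential operator with coefficients polynomial in $x$, and that it is even under $x\mapsto-x$. The parity holds because the formal expansion is unchanged when $\kappa^{1/2}$ and $x$ both change sign.

We regard $z$ as a point of the normal bundle of $\gamma$ in $N$, so that translation by a period of $\gamma$ includes the holonomy. For $|\omega|=1$, let $\mathcal S_\omega$ consist of the smooth functions $v(s,z,y)$ on $y\geq0$ that decay rapidly in $x$ with all derivatives, satisfy the boundary condition at $y=0$, and are multiplied by $\omega$ under translation by $2\pi$. Inner products are taken with $\dd s\dd z\dd y$ over $0\leq s\leq2\pi$. Both $L_0$ and $L_1$ are symmetric on $\mathcal S_\omega$. The gaps in the spectrum yield the following variant of Temple's inequality.

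\begin{lemma}\label{lem:temple}
Let $v_0,v_1\in\mathcal S_\omega$ with $v_0\neq0$ and $L_0v_0=0$, and put $w=L_0v_1+L_1v_0$. Then $L_1v_0$ is orthogonal to the kernel of $L_0$ in $\mathcal S_\omega$, and
\begin{equation}\label{eq:temple}
  \bigl|\ip{w}{v_1}+\ip{v_1}{L_1v_0}+\ip{(L_2+\rho^2)v_0}{v_0}\bigr|\leq\|w\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell$ be the least period of $\gamma$, which divides $2\pi$. Translation by $\ell$ is unitary, commutes with each $L_i$, and splits $\mathcal S_\omega$ into finitely many eigenspaces. Suppose first that $v_0$ and $v_1$ lie in one of them, with eigenvalue $\zeta$. For large $\kappa$ with $e^{i\kappa\ell}\zeta=1$, the function
\[
  u_\kappa=\kappa^{(n-1)/4}\chi(|x|^2)\,e^{i\kappa s}\,(v_0+\kappa^{-1/2}v_1)(s,\kappa^{1/2}x)
\]
descends to a thin tube around the closed geodesic. Here $\chi$ is a cutoff equal to one near zero. The tube is immersed in $M$, and summing over its sheets gives a function in the domain of $\Delta$. Where two sheets overlap, their phases $s$ have different differentials along $N$. Tangential integration by parts then shows that cross terms in the inner products below are $O(\kappa^{-\infty})$. We may thus compute on the tube, and we omit the common factor $\ell/2\pi$.

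By \eqref{eq:expansion}, $\|(\Delta-\kappa^2)u_\kappa\|=O(\kappa^{1/2})$, while $\|u_\kappa\|\to\|v_0\|$. Hence $\kappa^2$ is within $O(\kappa^{1/2})$ of the spectrum. In view of \eqref{eq:model}, the coset of $\Z$ in which $\kappa$ varies is $\rho+\Z$. That is, $\omega=e^{-2\pi i\rho}$.

Set $\mu=\kappa^2-\rho^2$. Every eigenvalue of $\Delta$ is either within $o(1)$ of $\mu$ or at distance at least $\kappa$ from it. The spectral theorem gives
\[
  |\ip{(\Delta-\mu)u_\kappa}{u_\kappa}|\leq o(1)\|u_\kappa\|^2+\kappa^{-1}\|(\Delta-\mu)u_\kappa\|^2.
\]
The right side tends to $\|w\|^2$. Since $\ip{L_0v_1}{v_0}=0$ and the rescaled volume density is $1+O(|x|^2/\kappa)$, the inner product on the left equals
\[
  \kappa^{1/2}\ip{L_1v_0}{v_0}+\ip{w}{v_1}+\ip{v_1}{L_1v_0}+\ip{(L_2+\rho^2)v_0}{v_0}+O(\kappa^{-1/2}).
\]
This proves \eqref{eq:temple} and $\ip{L_1v_0}{v_0}=0$.

In general, one nonzero component of $v_0$ already gives $\omega=e^{-2\pi i\rho}$. The last paragraph then applies to the components of $(v_0,v_1)$ in every eigenspace, and we sum over these orthogonal spaces. Polarizing $\ip{L_1v_0}{v_0}=0$ on the kernel of $L_0$ gives the orthogonality.
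\end{proof}

\subsection{The oscillator on a half-line}

Let $H=\frac12(-\partial_\eta^2+\eta^2-1)$ on $(0,\infty)$, and let $h_j$ be the Hermite functions, normalized in $L^2(0,\infty)$, so that $Hh_j=jh_j$. Let $I$ be the set of odd nonnegative integers in the Dirichlet case and of even ones in the Neumann case, and put $j_0=\min I$. With our boundary condition, $H$ has spectrum $I$ and orthonormal eigenbasis $(h_j)_{j\in I}$. For $j\in I$ and real $m$ with $j+m\notin I$, define
\[
  \psi_{j,m}=(H-j-m)^{-1}(\eta^3h_j),\qquad F_j(m)=\ip{\psi_{j,m}}{\eta^3h_j}.
\]
The function $\psi_{j,m}$ is smooth on $[0,\infty)$ and decays rapidly with all derivatives. For odd integers $m$ we have $\|\psi_{j,m}\|\leq\|\eta^3h_j\|$.

\begin{lemma}\label{lem:oscillator}
The following hold.
\begin{enumerate}
\item $\ip{\eta^3h_{j_0}}{h_l}\neq0$ for every $l\in I$.
\item Let $t_m=t_{-m}\geq0$ be a rapidly decreasing sequence indexed by the odd integers. If $\sum_mt_mF_j(m)$ is a polynomial function of $j\in I$, then every $t_m$ is zero.
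\end{enumerate}
\end{lemma}

\begin{proof}
Let $D=\{\pm1,\pm3\}$. The Hermite recurrence gives $\eta^3h_j=\sum_{d\in D}c_dh_{j+d}$, with
\[
  8c_3^2=(j+1)(j+2)(j+3),\quad 8c_1^2=9(j+1)^3,\quad 8c_{-1}^2=9j^3,\quad 8c_{-3}^2=j(j-1)(j-2).
\]
Terms with a negative index have coefficient zero, and the other $h_{j+d}$ are orthonormal. Put $\xi=j+m$. For $m\notin D$, the function
\[
  \psi^0=\sum_{d\in D}\frac{c_d}{d-m}\,h_{j+d}
\]
solves the differential equation $(H-\xi)\psi^0=\eta^3h_j$ with the \emph{opposite} boundary condition. Write $B\psi=\psi(0)$ in the Dirichlet case and $B\psi=\psi'(0)$ in the Neumann case. When $j=j_0$, write $\psi^0=p\,e^{-\eta^2/2}$. Then $-\frac12p''+\eta p'-\xi p$ is a nonzero multiple of $\eta^4$ or $\eta^3$, respectively. Solving for the coefficients of the polynomial $p$ gives
\begin{equation}\label{eq:bottom}
  B\psi^0=\frac{C}{\xi(2-\xi)(4-\xi)}\qquad\text{or}\qquad B\psi^0=\frac{C}{(1-\xi)(3-\xi)},\qquad C\neq0.
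\end{equation}
If $e_\xi$ is the decaying solution of $(H-\xi)e_\xi=0$, Green's identity reads
\begin{equation}\label{eq:green}
  \ip{\eta^3h_j}{e_\xi}=\tfrac12\bigl((\psi^0)'(0)e_\xi(0)-\psi^0(0)e_\xi'(0)\bigr).
\end{equation}
Taking $j=j_0$, $\xi=l$ and $e_\xi=h_l$ proves (1).

For (2), we use the values at zero of the parabolic cylinder functions \cite[Section~12.2]{DLMF}:
\begin{equation}\label{eq:weyl}
  \mathcal M(\xi)=\frac{e_\xi'(0)}{e_\xi(0)}=-2\,\frac{\Gamma(\frac{1-\xi}2)}{\Gamma(-\frac\xi2)}
  =2\tan\Bigl(\frac{\pi\xi}2\Bigr)\frac{\Gamma(1+\frac\xi2)}{\Gamma(\frac{1+\xi}2)}.
\end{equation}
Since $\psi_{j,m}=\psi^0-(B\psi^0/Be_\xi)e_\xi$, equation \eqref{eq:green} gives
\begin{equation}\label{eq:krein}
  F_j(m)=\sum_{d\in D}\frac{c_d^2}{d-m}+\mathcal R_j(m),\qquad \mathcal R_j(m)=Q(j+m)\,(B\psi^0)^2,
\end{equation}
where $Q=\mathcal M/2$ in the Dirichlet case and $Q=-1/(2\mathcal M)$ in the Neumann case. The function $Q$ has simple zeros at the nonnegative integers outside $I$. On $(-\infty,0)$ it is nonzero and of constant sign.

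For odd $m$ with $|m|\geq5$, it follows that $\mathcal R_j(m)=0$ unless $m<-j$. Also $|\mathcal R_j(m)|\leq2\|\eta^3h_j\|^2=O(j^3)$. Therefore
\begin{equation}\label{eq:tail}
  \sum_{|m|\geq5}t_mF_j(m)=\text{polynomial}+\sum_{m\leq-5}t_m\mathcal R_j(m),
\end{equation}
and the last sum is $O(j^{-\infty})$.

Next take $j\geq3$ and let $m\to d\in D$ in \eqref{eq:krein}. Write $l=j+d$ and $Q(\xi)=Q_1(\xi-l)+Q_2(\xi-l)^2+\cdots$. As $F_j$ has no pole at $d$, we have $Q_1(Bh_l)^2=1$, and hence
\[
  F_j(d)=\sum_{d'\neq d}\frac1{d'-d}\Bigl(c_{d'}^2-2c_d^2\,\frac{c_{d'}Bh_{j+d'}}{c_dBh_{j+d}}\Bigr)+c_d^2\,\frac{Q_2}{Q_1}.
\]
The sum is a rational function of $j$. Indeed, in terms of the unnormalized Hermite polynomials $H_l$, the coefficients of $\eta^3H_j$ are polynomials in $j$, and $BH_{l+2}/BH_l$ equals $-2(l+1)$ or $-2(l+2)$. By \eqref{eq:weyl}, $Q_2/Q_1=\pm\sigma(l)$, with a sign depending only on the boundary condition, where
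\[
  \sigma(\xi)=\frac{\mathrm d}{\mathrm d\xi}\log\frac{\Gamma(1+\frac\xi2)}{\Gamma(\frac{1+\xi}2)},
  \qquad \sigma(\xi+2)-\sigma(\xi)=\frac1{\xi+2}-\frac1{\xi+1}.
\]
So $F_j(d)\mp c_d^2\sigma(j+1)$ is rational in $j$ for each $d\in D$.

Suppose $t_1$ or $t_3$ is positive. Then the polynomial $\sum_{d\in D}t_dc_d^2$ is nonzero. The hypothesis and \eqref{eq:tail} give a rational function $\varrho$ with $\sigma(j+1)=\varrho(j)+O(j^{-\infty})$ on $I$. It must satisfy identically
\[
  \varrho(j+2)-\varrho(j)=\frac1{j+3}-\frac1{j+2}.
\]
The residues at even integers sum to $0$ on the left and to $-1$ on the right. Hence $t_1=t_3=0$.

The last sum in \eqref{eq:tail} is now both a polynomial and $O(j^{-\infty})$, so it vanishes for all $j\in I$. At $j=j_0$, the numbers $\mathcal R_{j_0}(m)$ with $m\leq-5$ have one sign, and they are nonzero by \eqref{eq:bottom}. The remaining $t_m$ therefore vanish.
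\end{proof}

\subsection{The third normal derivative}

We can now combine the last two lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Proposition~\ref{prop:egorov}, Lemma~\ref{lem:double} and \eqref{eq:a}, it suffices to show that $a=0$ along every geodesic $\gamma$ of $N$. We begin by separating variables in $L_0$. Put
\[
  L_z=-2i\partial_s-\partial_z^2+\ip{Rz}{z},\qquad L_y=-2i\partial_s-\partial_y^2+Ky^2.
\]
The propagator $V(s)$ of $L_zf=0$ is the metaplectic lift of the Jacobi flow of $N$ \cite[Chapter~4]{Folland}. It is unitary and preserves parity and the Schwartz class. Since the Jacobi fields are periodic, its monodromy is a scalar $\omega_0$. On functions with multiplier $\omega_0$, conjugation by $V(s)$ turns $L_z$ into $-2i\partial_s$ acting on periodic functions. Such a function therefore lies in the range of $L_z$ as soon as it is orthogonal to the kernel. Fix an even Schwartz solution $f$ of $L_zf=0$, of unit norm in $z$. For $n=2$, take $f=1$.

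Let $Y=re^{i\phi}$ be a complex solution of \eqref{eq:hill} with $\operatorname{Im}(\bar YY')=1$. Then $\phi'=r^{-2}$ and $r''+Kr=r^{-3}$. By Lemma~\ref{lem:double}, $r$ is periodic and $\phi(s+2\pi)=\phi(s)+2\pi$. For a function $\psi(\phi,\eta)$, the usual lens transform
\[
  (T\psi)(s,y)=r^{-1/2}e^{-i\phi/2}e^{ir'y^2/(2r)}\,\psi(\phi(s),y/r)
\]
is unitary for each $s$ and preserves the boundary condition. Direct differentiation gives
\begin{equation}\label{eq:lens}
  L_yT=2r^{-2}\,T(-i\partial_\phi+H).
\end{equation}
For $j\in I$, set $B_j=T(e^{-ij\phi}h_j)$ and $v_0=fB_j$. Then $v_0\in\mathcal S_{-\omega_0}$ and $L_0v_0=0$.

Expand the real periodic function $ar^5$ in the variable $\phi$ as $ar^5=\sum_{m\in\Z}u_me^{-im\phi}$. The part of $L_1v_0$ that is even in $z$ is
\begin{equation}\label{eq:even}
  ay^3v_0=r^{-2}f\sum_mu_m\,T\bigl(e^{-i(j+m)\phi}\eta^3h_j\bigr).
\end{equation}
As $r^{-2}\dd s=\dd\phi$, Lemma~\ref{lem:temple} gives
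\[
  0=\ip{L_1v_0}{fB_l}=2\pi u_{l-j}\ip{\eta^3h_j}{h_l},\qquad l\in I.
\]
Take $j=j_0$. By Lemma~\ref{lem:oscillator}(1) and $u_{-m}=\bar u_m$, we have $u_m=0$ for all even $m$.

For the odd part, write $\eta^2h_j=\sum_{d=0,\pm2}\alpha_dh_{j+d}$, where $\alpha_0=j+\frac12$, $4\alpha_2^2=(j+1)(j+2)$ and $4\alpha_{-2}^2=j(j-1)$. Then
\[
  (P_1+y^2P_2)v_0=(P_1f)B_j+\sum_{d=0,\pm2}\alpha_d\,(r^2e^{id\phi}P_2f)\,B_{j+d}.
\]
This is orthogonal to $\tilde fB_l$ for every $l\in I$ and every Schwartz solution $\tilde f$ of $L_z\tilde f=0$. For odd $\tilde f$ this follows from Lemma~\ref{lem:temple}, and for even $\tilde f$ from parity. Letting $j$ vary, we see that each of the four functions $P_1f$ and $r^2e^{id\phi}P_2f$ is orthogonal to the kernel of $L_z$. Choose odd preimages $f_*$ and $f_d$ under $L_z$; they do not depend on $j$. The function
\[
  v_1^{\mathrm{odd}}=-f_*B_j-\sum_{d=0,\pm2}\alpha_df_dB_{j+d}
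\]
satisfies $L_0v_1^{\mathrm{odd}}=-(P_1+y^2P_2)v_0$. Since the $B_l$ are orthonormal for each $s$, the number $\ip{v_1^{\mathrm{odd}}}{L_1v_0}$ is a polynomial in $j$.

The number $\ip{(L_2+\rho^2)v_0}{v_0}$ is also a polynomial in $j$. To see this, discard the terms of $L_2$ that are odd in $z$, which contribute nothing. The others are even in $y$. Eliminate $s$-derivatives of $B_j$ using $L_yB_j=0$, and conjugate by $T$. What remains are diagonal matrix elements of even polynomials in $\eta$ and $\partial_\eta$. These agree with the corresponding elements on the whole line, which are polynomials in $j$.

Finally, apply \eqref{eq:temple} with
\[
  v_1=v_1^{\mathrm{odd}}-\frac f2\sum_{m\text{ odd},\ |m|\leq m_0}u_m\,T\bigl(e^{-i(j+m)\phi}\psi_{j,m}\bigr).
\]
By \eqref{eq:lens}, $w=L_0v_1+L_1v_0$ is the part of the series \eqref{eq:even} with $|m|>m_0$. As $m_0\to\infty$, we have $\|w\|\to0$ while $\|v_1\|$ stays bounded. In the limit,
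\[
  \pi\sum_{m\text{ odd}}|u_m|^2F_j(m)=\ip{v_1^{\mathrm{odd}}}{L_1v_0}+\ip{(L_2+\rho^2)v_0}{v_0}.
\]
The right side is a polynomial in $j\in I$. Lemma~\ref{lem:oscillator}(2), with $t_m=|u_m|^2$, shows that $u_m=0$ for odd $m$ as well. Hence $a=0$.
\end{proof}

\end{document}
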